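\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\def\F{\mathbb F}\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\T{\mathbb T}
\def\cO{\mathcal O}\def\cC{\mathcal C}\def\cK{\mathcal K}\def\fM{\mathfrak M}
\def\ol{\overline}\def\one{\mathbf 1}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\St}{St}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\title{Hypergeometric Galois representations and elliptic curves over CM fields}
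\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Li, Long and Tu asked whether the Galois representations attached to hypergeometric data are automorphic. We study this question in rank two over an arbitrary CM field. We prove that every elliptic curve over every CM field is modular; this was open for the fields containing a primitive fifth root of unity. We then prove automorphy for the data $\{a,b\},\{1,1\}$, under a condition on the power of $2$ in the denominators, at every argument in a CM field outside one finite set. Both results rest on a new automorphy lifting theorem in weight zero over CM fields, in which the two congruent representations need not have the same reduction type at the places above $p$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Hypergeometric data}
Euler's integral for $_2F_1(a,b;1;t)$ has an arithmetic counterpart. Let $a,b\in\Q\smallsetminus\Z$ have common denominator $M$, let $K$ be a number field containing $\zeta_M$, and let $t\in K\smallsetminus\{0,1\}$. One eigenspace in $H^1$ of the curve
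\begin{equation}\label{eq:curve}
y^M=x^{Mb}(1-x)^{-Mb}(1-tx)^{-Ma}
\end{equation}
is a compatible system $W(a,b;t)$ of $2$-dimensional representations of $G_K$. At almost all primes $\wp$ of $K$,
\begin{equation}\label{eq:trace}
\Tr W(a,b;t)(\Frob_\wp)=-\sum_{x\in\kappa_\wp}B(x)\,\ol B(1-x)\,\ol A(1-tx).
\end{equation}
Here $\kappa_\wp$ is the residue field, and $A$ and $B$ are the $Ma$-th and $Mb$-th powers of the $M$-th power residue symbol. Up to a twist of order at most $2$, this is the representation that Katz \cite{Katz} attaches to the datum $HD=\{\{a,b\},\{1,1\};1/t\}$, in the notation of \cite{LLT}.

A \emph{CM field} is a totally imaginary quadratic extension of a totally real number field, for instance $\Q(\zeta_M)$ with $M\ge3$. A compatible system is \emph{automorphic} if its Frobenius polynomials are, at almost all places, the Hecke polynomials of an automorphic representation of a general linear group. An elliptic curve is \emph{modular} if its $H^1$ is automorphic.

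\subsection{The purpose of this paper}
The first of the three questions raised by Li, Long and Tu in \cite{LLT} is whether hypergeometric Galois representations are automorphic. They answer it for seven data arising from Whipple's $_7F_6$ formula, whose representations extend to $G_\Q$. In general the argument lies in a cyclotomic field and no such extension exists. Already for $a=b=\frac12$ one meets the modularity conjecture for elliptic curves over CM fields. Our first result settles it.

\begin{theorem}\label{thm:ell}
Every elliptic curve over every CM field is modular.
\end{theorem}

Potential modularity was proved in \cite{ACC}. Allen, Khare and Thorne \cite{AKT} showed that a positive proportion of curves are modular when $\zeta_5\notin K$, and Caraiani and Newton \cite{CN} obtained all curves over infinitely many imaginary quadratic fields. Recently OpenAI \cite{OAI} treated all imaginary quadratic fields, and Le Hung \cite{LH} treated totally real fields and CM fields not containing $\zeta_5$. Thus Theorem \ref{thm:ell} is new for the fields containing $\zeta_5$, among them $\Q(\zeta_M)$ whenever $5\mid M$.

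Our second result allows arbitrarily large denominators. It is new over CM fields whether or not they contain $\zeta_5$.

\begin{theorem}\label{thm:hg}
There is a finite set $\mathcal E\subset\ol\Q$ with the following property. Let $a,b\in\Q\smallsetminus\Z$ have common denominator $M$, and suppose that the product of the denominators of $a+b$ and $a-b$ is not divisible by $4$. Then $W(a,b;t)$ is automorphic for every CM field $K$ containing $\zeta_M$ and every $t\in K\smallsetminus(\mathcal E\cup\{0,1\})$.
\end{theorem}

The set $\mathcal E$ does not depend on $a$, $b$ or $K$. It consists of CM points on three elliptic pencils; see \S\ref{ss:proofhg}. The hypothesis on $a,b$ holds whenever $M$ is odd, and it is there because we use no congruences modulo $2$.

Darmon \cite{Dar} proposed to prove modularity of these motives over totally real fields by a chain of congruences, assuming a lifting conjecture. Mocanu, Pacetti and Villagra Torcomian \cite{MPV} made this unconditional for rational $t$, under a similar $2$-adic condition and some restrictions on $t$. They note that \cite{LH} extends their results to totally real $t$. We borrow from them the auxiliary prime power that creates a good dihedral prime in the sense of \cite{KW}.

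\subsection{An example}
The datum $\{\{\frac12,\frac12,\frac12\},\{1,1,1\};\lambda\}$ of \cite[\S1.3]{LLT} comes from a pencil of K3 surfaces. By \cite{AOP}, for $\lambda\ne0,1$ its representation is a quadratic twist of the symmetric square of $H^1$ of an elliptic curve over $\Q(\lambda)$. By Theorem \ref{thm:ell} and the Gelbart--Jacquet lift, it is automorphic for every $\lambda\neq0,1$ in every CM field.

Next let $M$ be odd and let $a,b$ have exact denominator $M$. The curve \eqref{eq:curve} has genus $M-1$, and its $H^1$ is the sum of the $W(ra,rb;t)$ with $0<r<M$. For $K$ and $t$ as in Theorem \ref{thm:hg}, its $L$-function is therefore a product of $M-1$ automorphic $L$-functions for $\GL_2$ over $K$, up to finitely many Euler factors.

\subsection{Main result on automorphy lifting}
Let $\epsilon$ denote the $p$-adic cyclotomic character. We normalize Hodge--Tate weights so that $\epsilon^{-1}$ has weight $1$.

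\begin{definition}
A continuous $\rho:G_F\to\GL_2(\ol\Q_p)$ has \emph{weight zero} if it is unramified almost everywhere and de Rham above $p$, with Hodge--Tate weights $\{0,1\}$ at every embedding.

A representation $\ol\rho:G_F\to\GL_2(\ol\F_p)$ is \emph{decomposed generic} if there is a prime $l\ne p$, split completely in $F$, such that at each $v\mid l$ it is unramified and the ratio of its Frobenius eigenvalues is not $l^{\pm1}$. We call $\ol\rho$ \emph{good} if its restriction to $G_{F(\zeta_p)}$ is irreducible and decomposed generic. We call it \emph{exceptional} if $p=5$ and the projective image of $G_{F(\zeta_5)}$ is $\PSL_2(\F_5)$.
\end{definition}

\begin{theorem}\label{thm:lift}
Let $F$ be a CM field and $p$ an odd prime. Let $\rho,\rho':G_F\to\GL_2(\ol\Q_p)$ have weight zero and the same reduction $\ol\rho$, and suppose that $\ol\rho$ is good. If $\ol\rho$ is exceptional, suppose also that $\det\rho=\det\rho'=\epsilon^{-1}$ and that there is a prime $u\ne5$ such that, at each place above $u$, $\ol\rho$ is ramified and inertia acts unipotently under $\rho$ and $\rho'$.

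If $\rho'$ comes from a cuspidal automorphic representation of weight zero, then so does $\rho$.
\end{theorem}

The closest earlier result is \cite[Theorem 5.2]{CN}. It requires $\rho$ and $\rho'$ to have the same type at each $v\mid p$, the types being potentially crystalline ordinary, non-ordinary, and not potentially crystalline. It also excludes exceptional $\ol\rho$ when $\zeta_5\in F$. Theorem \ref{thm:hg} needs the first restriction removed, and our proof of Theorem \ref{thm:ell} needs the second relaxed.

\subsection{Geometric perspective}
Putting a power of $p$ into the denominators of $a$ and $b$ does not change $W(a,b;t)$ modulo $p$, but it does change the reduction of \eqref{eq:curve} at $p$. Artin--Schreier components appear, and an ordinary fibre is typically replaced by a non-ordinary one. Since $t$ is given, there is no parameter left with which to restore the match.

Over totally real fields one changes the type by producing a new eigenform \cite{Gee,Kis09}. Over CM fields the corresponding cohomology may be entirely torsion. We compare Euler characteristics of patched complexes instead, combining the formalism of \cite[\S6.3]{ACC} with the Breuil--M\'ezard philosophy of \cite{GK}. The main local fact is that the deformation rings of the trivial representation with non-scalar tame type are domains. A linear relation among the characters of $\PGL_2(\F_q)$ then forces all Barsotti--Tate components to have the same multiplicity.

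Section \ref{sec:prelim} states the results that we quote. Theorem \ref{thm:lift} is proved in \S\ref{sec:lift}, Theorem \ref{thm:ell} in \S\ref{sec:ell}, and Theorem \ref{thm:hg} in \S\ref{sec:hg}. In two places we use a construction from the literature rather than a printed statement, namely in Remark \ref{rk:u} and in the proof of Proposition \ref{prop:patch}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Base change and residual images}
Let $F'/F$ be a solvable extension of CM fields, and let $\rho|_{G_{F'}}$ be irreducible of weight zero. Then $\rho$ is automorphic if and only if $\rho|_{G_{F'}}$ is \cite[Proposition 6.5.13]{ACC}. We use freely the existence of solvable totally real extensions of the maximal totally real subfield $F^+$ that have prescribed completions at finitely many places and are linearly disjoint from a given extension. We write $\widetilde K$ for the Galois closure of $K$ over $\Q$.

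\begin{lemma}[{\cite[Lemmas 7.1.1--7.1.3]{ACC}, \cite[Lemma 2.3]{AN}}]\label{lem:big}
\begin{enumerate}
\item A semisimple compatible system of weight zero representations of $G_K$ is a sum of two Hecke characters, or is induced from a Hecke character, or stays irreducible on every open subgroup. In the last case, for $p$ in a set of density one, the image of $G_{\widetilde K}$ under each reduction in characteristic $p$ contains a conjugate of $\SL_2(\F_p)$.
\item If $p\ge5$ and $\ol\rho(G_{\widetilde K})\supset\SL_2(\F_p)$, then $\ol\rho$ is good over $K(\zeta_N)$ for every $N$.
\end{enumerate}
\end{lemma}

For (2), apply \cite[Lemma 2.3]{AN} over $\widetilde K(\zeta_{Np})$, noting that $\SL_2(\F_p)$ is perfect.

\subsection{Local deformation rings}\label{ss:local}
Let $p$ be odd. Let $\cO$ be the ring of integers of a finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $\F$. We take it so large that all irreducible components below are geometrically irreducible. For an $\cO$-scheme $X$ we write $\ol X$ for its special fibre and $[\ol X]$ for the associated cycle.

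Let $L/\Q_p$ be finite, with residue field $\F_q$, $q=p^f$, and ramification index $e$. Assume
\begin{equation}\label{eq:L}
\zeta_p\in L,\qquad f\ge2,\qquad e\ge2(p-1).
\end{equation}
Let $R^\square$ classify lifts with determinant $\epsilon^{-1}$ of the trivial representation $G_L\to\GL_2(\F)$. Put $\cK=\PGL_2(\cO_L)$ and let $I\subset\cK$ be the Iwahori subgroup.

The irreducible representations of $\PGL_2(\F_q)$ in characteristic $0$ are $\one$, $\sgn$, $\St$, $\St\otimes\sgn$, and those of dimension $q\pm1$, which we call \emph{regular}. Their values at a nontrivial unipotent element are $1,1,0,0$ and $\pm1$. Orthogonality of the columns of the character table therefore gives a relation among their reductions modulo $p$:
\begin{equation}\label{eq:brauer}
[\ol\one]+[\ol{\sgn}]+\sum_{\dim\sigma=q+1}[\ol\sigma]-\sum_{\dim\sigma=q-1}[\ol\sigma]=0.
\end{equation}
We need one more representation of $\cK$. Choose embeddings $\tau_1,\dots,\tau_f$ of $L$ that lift the $f$ embeddings of $\F_q$, and put
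\[
\Lambda=\sgn\otimes\bigotimes_{j=1}^f\big(\Sym^{p-1}\cO^2\otimes{\det}^{(1-p)/2}\big)\circ\tau_j .
\]
Its reduction is the irreducible representation $\ol\St$.

A \emph{datum} is $\Lambda$ or a lattice in an irreducible representation of $\PGL_2(\F_q)$. To each datum $\sigma$, Kisin \cite{Kis08} attaches a reduced $\cO$-flat closed subscheme $X(\sigma)\subset\Spec R^\square$. It parametrizes potentially semistable lifts with the corresponding weight and type, and it is empty or of pure dimension $4+[L:\Q_p]$. Thus $X(\one)$ parametrizes crystalline lifts of weight zero, and $X(\St)$ semistable ones. A regular $\sigma$ corresponds to a tame inertial type $\eta\oplus\eta^{-1}$ with $\eta^2\ne1$.

\begin{theorem}[Caraiani--Emerton--Gee--Savitt \cite{CEGS1,CEGS2}]\label{thm:CEGS}
Let $\sigma$ be $\one$, $\sgn$ or regular.
\begin{enumerate}
\item The scheme $\ol X(\sigma)$ is generically reduced. Each generic point of $\ol X(\one)$ occurs in $[\ol X(\sigma)]$ with multiplicity equal to the multiplicity $[\ol\sigma:\ol\one]$ of the trivial representation in $\ol\sigma$.
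\item If the Kisin variety of type $\sigma$ is connected, then $X(\sigma)$ is irreducible or empty.
\end{enumerate}
\end{theorem}

Part (1) is the geometric Breuil--M\'ezard theorem of \cite{CEGS2}. For (2), the moduli space of Breuil--Kisin modules with tame descent data is flat with reduced special fibre \cite{CEGS1}. So $X(\sigma)[1/p]$ is connected by the argument of \cite[Corollary 2.4.10]{Kis09}, and it is also regular. Since $p$ is odd, fixing the determinant only removes a power series variable.

Now let $L$ have residue characteristic different from $p$, with $q\equiv1 \bmod p$, and define $R^\square$ as before. Fix a character $\chi$ of $\F_q^\times$ of order $p$, viewed both on $I$ and on inertia. The \emph{data} are now the characters $\one$ and $\chi$ of $I$. Let $X(\one)$ and $X(\chi)$ be the loci where inertia has characteristic polynomial $(Y-1)^2$ and $(Y-\chi)(Y-\chi^{-1})$. By Taylor \cite{Tay08} (see \cite[\S5.3]{CN}), they have the same special fibre, all their components have dimension $4$ and generic characteristic $0$, and $X(\chi)$ is irreducible. Moreover, the special fibres of distinct components of $X(\one)$ have no component in common.

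\subsection{Local-global compatibility}

\begin{theorem}[Hevesi {\cite[Theorem 1.4 and \S5]{Hev}}]\label{thm:Hev}
Let $F$ be a CM field, and let $S$ be a finite set of finite places, stable under conjugation and containing those above $p$. Assume:
\begin{enumerate}
\item every prime that lies below $S$ or ramifies in $F$ splits in an imaginary quadratic subfield of $F$;
\item for each $p$-adic place of $F^+$ there is a second one such that the local degrees of the remaining $p$-adic places add up to at least $\frac12[F^+:\Q]$.
\end{enumerate}
Consider the cohomology of $\GL_2/F$ at a neat level, maximal at $p$ and outside $S$, with coefficients given by a weight and a type at each $v\mid p$. Let $\T$ be its Hecke algebra, localized at a non-Eisenstein, decomposed generic maximal ideal.

Then there is an ideal $J\subset\T$, with $J^\delta=0$ for some $\delta$ depending only on $[F:\Q]$, such that for each $v\mid p$ the representation $G_{F_v}\to\GL_2(\T/J)$ factors through Kisin's ring of that weight and type. Moreover each element of the Bernstein centre at $v$, multiplied by a power of $p$ that is independent of the level, acts in $\T/J$ as the function on Kisin's ring given by the local Langlands correspondence.
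\end{theorem}

Under the same hypotheses, \cite[Theorem 3.1.1]{ACC} gives the expected characteristic polynomials at tamely ramified places away from $p$, again modulo an ideal of bounded nilpotence.

\subsection{Modular elliptic curves with given $5$-torsion}

\begin{theorem}[{\cite[Proposition 9.13]{AKT}, \cite[Proposition 6.1.5]{CN}}]\label{thm:AKT}
Let $F$ be any CM field and $F^{\rm av}/F$ a finite Galois extension. Let $\ol\rho:G_F\to\GL_2(\F_5)$ be decomposed generic with cyclotomic determinant. Then there are a solvable CM extension $F'/F$, linearly disjoint from $F^{\rm av}$, and a modular elliptic curve $E''/F'$ such that $\ol\rho|_{G_{F'}}$ is decomposed generic and isomorphic to $E''[5]$.
\end{theorem}

\begin{remark}\label{rk:u}
We also need the places above a given prime $u>5$ to split in $F'$. This is not part of the printed statement, but the proof provides it. There $F'$ is chosen first, subject only to having large enough completions above $2$, $3$ and $5$, to the linear disjointness, and to preserving decomposed genericity. The curve $E''$ is then found over $F'$. Splitting above $u$ is compatible with these conditions.
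\end{remark}

\section{Automorphy lifting in weight zero}\label{sec:lift}

\subsection{Tame deformation rings of the trivial representation}
In this subsection and the next, $L$ satisfies \eqref{eq:L}.

\begin{prop}\label{prop:domain}
If $\sigma$ is regular, then $X(\sigma)$ is irreducible or empty.
\end{prop}

\begin{proof}
We connect the points of the Kisin variety by projective lines, as is done without descent data in \cite{Kis09,Gee}.

Put $n=e/(p-1)\ge2$. Let $d=q-1$ if $\dim\sigma=q+1$, and $d=q^2-1$ otherwise. Write $\eta$ as the $c_i$-th power of the $i$-th fundamental character of order $d$, and put
\[
A_i=\{m\in\Z: m\equiv\pm c_i \bmod d\}.
\]
Then $A_i$ depends only on $i\in\Z/f\Z$, it is the union of two distinct nonzero residue classes, and $pA_{i-1}\subset A_i$.

The residual representation is trivial, and so is its \'etale $\varphi$-module with descent data. Hence a point of the Kisin variety is a family $(\fM_i)_{i\in\Z/f\Z}$ of lattices in $\ol\F((z))^2$, stable under $z\mapsto\zeta z$ for $\zeta\in\mu_d$, such that
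\begin{itemize}
\item $\mu_d$ acts on $\fM_i/z\fM_i$ through $\zeta^{c_i}\oplus\zeta^{-c_i}$;
\item $\varphi^*\fM_{i-1}\subset\fM_i$ with colength $de$, where $\varphi$ is the substitution $z\mapsto z^p$.
\end{itemize}
(When $d=q^2-1$ there are $2f$ lattices, which the descent datum identifies in pairs.) The colength condition is equivalent to $\det\fM_i=(z^{dn})$ for all $i$.

The diagonal torus of $\GL_2(\ol\F)$ acts on this projective variety, so each connected component contains a fixed point. The fixed points are the families $\fM_i=\langle z^{a_i}e_1,z^{b_i}e_2\rangle$ with
\begin{equation}\label{eq:ineq}
a_i\in A_i,\qquad a_i+b_i=dn,\qquad a_i\le pa_{i-1},\qquad b_i\le pb_{i-1}.
\end{equation}
These inequalities force all $a_i$ and $b_i$ to be positive.

Call two fixed points \emph{adjacent} if they differ at a single index $i$, at which $a_i<a_i'$ are consecutive elements of $A_i$. In that case $a_i\equiv b_i' \bmod d$. Replace $\fM_i$ by
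\[
(\fM_i\cap\fM_i')+\ol\F[[z]]\,(\alpha z^{a_i}e_1+\beta z^{b_i'}e_2),\qquad[\alpha:\beta]\in\mathbb P^1 .
\]
This lattice has the right type and determinant, and it lies between $\fM_i\cap\fM_i'$ and $\fM_i+\fM_i'$. Since $f\ge2$, the neighbouring lattices are unchanged, so both inclusions persist. Thus adjacent points lie in the same connected component.

Take a fixed point and choose $i$ with $|a_i-b_i|$ maximal. By symmetry we may assume $a_i<b_i$. Then $a_i$ is the smallest of all the exponents, and $b_i$ is the largest. Suppose $b_i-a_i>d$. Let $a_i'$ be the successor of $a_i$ in $A_i$, and put $b_i'=dn-a_i'$. Since $pa_{i-1}$ lies in $A_i$ and exceeds $a_i$, we have $a_i'\le pa_{i-1}$. Since $b_i>3d/2$, we have
\[
pb_i'>3(b_i-d)>b_i\ge b_{i+1}.
\]
So \eqref{eq:ineq} still holds, and we have moved to an adjacent point with smaller $\sum_j|a_j-b_j|$.

After finitely many moves, $|a_j-b_j|<d$ for all $j$. Then $a_j$ is one of the two elements of $A_j$ strictly between $d(n-1)/2$ and $d(n+1)/2$. All $2^f$ such choices satisfy \eqref{eq:ineq}, because $p(n-1)\ge n+1$, and they are linked by adjacency. So the Kisin variety is connected, and Theorem \ref{thm:CEGS}(2) applies.
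\end{proof}

\subsection{Ordinary deformation rings}
Let $\psi:G_L\to\cO^\times$ have trivial reduction. Let $Y_\psi\subset\Spec R^\square$ be the locus of lifts that have an invariant line on which $G_L$ acts by $\psi$ times an unramified character. The next lemma is essentially in \cite{Ger} and \cite[\S5.3]{CN}.

\begin{lemma}\label{lem:ord}
\begin{enumerate}
\item The set $\ol Y_\psi$ does not depend on $\psi$. If $\psi$ is ramified, then $Y_\psi$ is irreducible with generic characteristic $0$.
\item The scheme $Y_1$ has two components $X_{\rm ord}$ and $X_{\rm st}$. The first is the ordinary locus of $X(\one)$, and $X(\St)=X(\one)\cup X_{\rm st}$.
\item We have $\ol X_{\rm ord}\not\subset\ol X_{\rm st}$ and $\ol X_{\rm st}\not\subset\ol X(\one)$.
\item The cycles $[\ol\cC]$, for $\cC$ a component of $X(\St)$, are linearly independent.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\mathcal A=\cO[[s]]$. Let $\psi_s$ be $\psi$ times the unramified character sending Frobenius to $1+s$. Then $Y_\psi$ is the proper image of the scheme of triples (lift, line, $s$). The special fibre of this scheme does not depend on $\psi$, and its closed fibre is $\mathbb P^1$.

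Once the line is fixed, a lift is a cocycle with values in $\mathcal A(\epsilon\psi_s^2)$. The maximal pro-$p$ quotient of $G_L$ has a single relation. So these cocycles are cut out by one linear equation $\sum\delta_jc_j=0$ in their values $c_j$ on generators. By local duality, the $\delta_j\in\mathcal A$ generate the same ideal as the elements $\psi_s^2(g)-1$. The equation is thus nonzero modulo $\varpi$.

If $\psi$ is ramified, this ideal has height two, so the equation is irreducible. This proves (1). If $\psi=1$, the equation is $s$ times a linear form with a unit coefficient. The linear form defines $X_{\rm ord}$, and $s=0$ defines $X_{\rm st}$. A semistable lift that is not crystalline is an extension of $\epsilon^{-1}$ by $1$, which gives (2).

Points of $\ol X_{\rm st}$ have trivial semisimplification, while $s$ does not vanish on $\ol X_{\rm ord}$. On the other hand, $\ol X_{\rm st}$ contains the point $\left(\begin{smallmatrix}1&yc\\0&1\end{smallmatrix}\right)$ over $\F[[y]]$, where $c$ is the Kummer class of a uniformizer. This is not finite flat modulo $y^2$, so it is not in $\ol X(\one)$. This proves (3). Finally, (4) follows from (3) and the generic reducedness of $\ol X(\one)$.
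\end{proof}

For $\sigma=\St$ or $\Lambda$, let $\mathsf T_\sigma$ generate the rank one $\cO$-module of Hecke operators on $\sigma$ supported on the double coset of $\operatorname{diag}(\varpi_L,1)$. The corresponding space for $\ol\St$ is one-dimensional \cite{BL}. So $\mathsf T_{\St}$ and $\mathsf T_\Lambda$ agree modulo $\varpi$ up to a unit.

The local Langlands correspondence turns $\mathsf T_\sigma$ into a function on $X(\sigma)[1/p]$. By weak admissibility, this function is a $p$-adic unit exactly at the ordinary points. For $\St$ these are the points of $Y_1$. For $\Lambda$ they lie in $Y_\psi$, where the restriction of $\psi$ to inertia corresponds by class field theory to $\sgn\cdot\prod_j\tau_j^{(p-1)/2}$. This character is nontrivial and has trivial reduction.

\subsection{Patching}
Let $\rho,\rho'$ be as in Theorem \ref{thm:lift}. The characters $\epsilon\det\rho$ and $\epsilon\det\rho'$ have finite order, and their ratio has $p$-power order. The obstruction to a square root of the first lies in $\operatorname{Br}(F)[2]$. So over a solvable CM extension they have congruent square roots, and we may twist by these.

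We now make the usual solvable base changes, as in the proof of \cite[Theorem 5.2]{CN}. We keep $\ol\rho$ good, and in the exceptional case we keep the places above $u$ unramified. We may then assume the following.
\begin{itemize}
\item $\zeta_p\in F$ and $\det\rho=\det\rho'=\epsilon^{-1}$. The representation $\rho'$ comes from a cuspidal $\pi$ on $\PGL_2$ that has Iwahori-fixed vectors at all finite places.
\item $\pi$ and $\rho$ are unramified outside a set $S=S_p\sqcup S_1\sqcup S_0$ as in Theorem \ref{thm:Hev}. Here $S_p$ consists of the places above $p$. The set $S_0$ consists of the places above $u$ in the exceptional case, and is empty otherwise.
\item $\ol\rho$ is trivial at each place of $S'=S_p\cup S_1$. At $v\in S_p$ the field $F_v$ satisfies \eqref{eq:L} and $\rho$ is semistable. At $v\in S_1$ inertia acts unipotently under $\rho$.
\end{itemize}
Put $l_0=[F^+:\Q]$. We consider deformations with determinant $\epsilon^{-1}$ that are framed and unrestricted at $S'$, and on which inertia at $S_0$ has characteristic polynomial $(Y-1)^2$.

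The role of $S_0$ is to exclude one class from the dual Selmer group. Local conditions are used against the same class in \cite{Tay03,KT}.

\begin{lemma}\label{lem:TW}
There is an integer $r$ with the following property. For every $N$ there is a set $Q_N$ of $r$ places $v\notin S$ of degree one, with $q_v\equiv1\bmod p^N$ and with $\ol\rho(\Frob_v)$ having distinct eigenvalues, such that the deformation ring allowing ramification at $Q_N$ is topologically generated over $\widehat\bigotimes_{v\in S'}R_v^\square$ by $g=r+|S'|-1-3l_0$ elements.
\end{lemma}

\begin{proof}
At $v\in S_0$, a first order deformation satisfies our condition exactly when its restriction to inertia is trivial, because a nilpotent lift of a nonzero nilpotent matrix is conjugate to that matrix. So the local tangent space is the unramified subspace of $H^1(F_v,\ad^0\ol\rho)$. It has dimension $h^0(F_v,\ad^0\ol\rho)$, and its annihilator is again the unramified subspace. By the Greenberg--Wiles formula, it is therefore enough to choose $Q_N$ killing the classes $c\in H^1(G_{F,S},\ad^0\ol\rho)$ that are unramified at $S_0$.

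Let $F_0$ be the field cut out by $\ad^0\ol\rho$. The Chebotarev argument of \cite[Theorem 2.49]{DDT} supplies such a set $Q_N$, provided that every nonzero such $c$ stays nonzero over $F_0(\zeta_{p^N})$.

Suppose that $c$ dies over this field. The subgroup $\Gal(F_0(\zeta_{p^N})/F_0)$ is central in $\Gal(F_0(\zeta_{p^N})/F)$, and $\ad^0\ol\rho$ has no invariants. So $c$ comes from $H^1(\Gal(F_0/F),\ad^0\ol\rho)$. This group is zero unless $\ol\rho$ is exceptional, by Dickson's classification and \cite[Lemma 2.48]{DDT}. In the exceptional case, inertia at a place of $S_0$ maps onto a Sylow $5$-subgroup of $\Gal(F_0/F)$. The class $c$ vanishes on this subgroup, and hence $c=0$.
\end{proof}

Let $U\subset\PGL_2(\mathbb A_F^\infty)$ be Iwahori at $S_1\cup S_0$ and equal to $\PGL_2(\cO_v)$ elsewhere. A \emph{coefficient module} is a tensor product $\sigma=\bigotimes_{v\in S'}\sigma_v$ of finitely generated $\cO$-modules with continuous $U_v$-actions. Let $C(\sigma)$ be the complex computing equivariant homology at level $U$ with coefficients in $\sigma$, localized at the maximal ideal $\mathfrak m$ of $\ol\rho$. Put
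\[
R_\infty=\Big(\widehat\bigotimes_{v\in S'}R_v^\square\Big)[[x_1,\dots,x_g]],\qquad S_\infty=\cO[[y_1,\dots,y_{r+4|S'|-1}]],\qquad\mathfrak a=(y_j).
\]
If each $\sigma_v$ is a datum, let $X_\infty(\sigma)\subset\Spec R_\infty$ be defined by the $X(\sigma_v)$. Its components are products of local components, and they have dimension
\[
D=1+3|S'|+2l_0+g=\dim S_\infty-l_0 .
\]

\begin{prop}\label{prop:patch}
Let $\Sigma$ be a finite collection of coefficient modules. There are perfect complexes $C_\infty(\sigma)$ of $S_\infty$-modules for $\sigma\in\Sigma$, a finite $S_\infty$-algebra $\T_\infty$ acting on their homology $H_*(\sigma)$, and a surjection from $R_\infty$ to a quotient of $\T_\infty$ by a nilpotent ideal, with the following properties.
\begin{enumerate}
\item Short exact sequences in $\Sigma$ give long exact sequences of $\T_\infty$-modules. Hecke operators at $v\mid p$ act on the $H_*(\sigma)$. They commute with $\T_\infty$ and are compatible with reduction modulo $\varpi$.
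\item If each $\sigma_v$ is a datum, then $H_*(\sigma)$ is supported on $X_\infty(\sigma)$. At a point of the support of characteristic $0$, a Hecke operator at $v\mid p$ has a single eigenvalue, which is given by the local Langlands correspondence.
\item We have $C_\infty(\sigma)\otimes^{\mathbb L}S_\infty/\mathfrak a\simeq C(\sigma)$. The representation $\rho$ defines a point $x_\rho$ of $\Spec R_\infty$. If $x_\rho$ lies in $\Spec\T_\infty$, then it lies over $\mathfrak a$ and gives the Hecke eigenvalues of $\rho$.
\end{enumerate}
\end{prop}

\begin{proof}
This is the construction of \cite[\S\S6.4--6.5]{ACC}, in the form for $\PGL_2$ given in \cite[Appendix]{AKT} and \cite[\S\S5.5--5.6]{CN}. Two coefficient systems are patched there. We check that the inputs are available for every $\sigma\in\Sigma$.

Let $\Delta_N$ be the group of diamond operators of $p$-power order at $Q_N$. Let $C_N(\sigma)$ be the complex at level $U_1(Q_N)$, localized at $\mathfrak m$ and at one Frobenius eigenvalue for each place of $Q_N$. As usual, $C_N(\sigma)\otimes^{\mathbb L}_{\cO[\Delta_N]}\cO\simeq C(\sigma)$.

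\emph{Perfectness.} The level need not be neat. However, since $\zeta_p\in F$ and $\mathfrak m$ is non-Eisenstein, the localized homology with coefficients in $\F$ vanishes in degrees above $3l_0$, at every level (\cite[\S5]{AKT}, \cite[\S5.5]{CN}). Pass to a subgroup of index prime to $p$ that is pro-$p$ at $S_p$. There each coefficient module over $\F$ that we use is a successive extension of trivial ones, so the same vanishing holds for it. Hence $C_N(\sigma)$ is perfect over $\cO[\Delta_N]$, and the ranks of a minimal model are independent of $N$.

\emph{Galois representations.} At neat levels for $\GL_2$, the Hecke algebras carry Galois representations with the required properties at $S\cup Q_N$, modulo ideals of bounded nilpotence. This is Theorem \ref{thm:Hev} together with \cite[Theorems 2.3.7 and 3.1.1]{ACC}. For odd $p$, the cohomology of $\PGL_2$ injects into that of $\GL_2$. The Hochschild--Serre spectral sequence for a neat normal subgroup then transfers these properties to the homology of $C_N(\sigma)\otimes^{\mathbb L}\cO[\Delta_N]/J$, for any ideal $J$, as in the references above. Only a bounded range of degrees is involved, so the exponent of nilpotence stays bounded independently of $N$ and $J$.

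\emph{The limit.} Adjoin framing variables, and fix a nonprincipal ultrafilter on the integers $N$. For each open ideal $J\subset S_\infty$, take the ultraproduct of the minimal models of $C_N(\sigma)\otimes^{\mathbb L}S_\infty/J$, and then take the limit over $J$. This defines $C_\infty(\sigma)$. The homology groups at each stage are finite of bounded order, so both operations are exact and functorial on them. This gives (1).

Let $\T_\infty$ be the image of the patched Hecke algebra in the endomorphisms of $\bigoplus_{\sigma\in\Sigma}H_*(\sigma)$. By Lemma \ref{lem:TW}, the patched deformation ring is a quotient of $R_\infty$. It is an $S_\infty$-algebra, and modulo $\mathfrak a$ it is the deformation ring without $Q_N$. The uniform bound on nilpotence gives a surjection from it to a quotient of $\T_\infty$ by a nilpotent ideal. This yields (2) and (3).
\end{proof}

\subsection{A proof of Theorem \ref{thm:lift}}
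Let $\sigma^0$ be the coefficient module that is $\St$ at $S_p$ and $\one$ at $S_1$. We take $\Sigma$ to contain the finitely many modules that appear below. For a component of $X_\infty(\sigma)$ with generic point $\xi$, define its \emph{multiplicity} to be
\[
\sum_i(-1)^i\operatorname{length}H_i(\sigma)_\xi .
\]
We will show that the multiplicities of the components of $X_\infty(\sigma^0)$ are all zero or all nonzero. It is enough to change one local component at a time.

So fix $v\in S'$. At each $w\ne v$, use the datum $\sigma^0_w$ and fix a component $\cC_w$ of $X(\sigma_w^0)$. For a datum $\sigma$ at $v$ and a component $\cC$ of $X(\sigma)$, let $m(\sigma,\cC)$ be the multiplicity of $\cC\times\prod_w\cC_w$. Put
\[
Z(\sigma)=\sum_\cC m(\sigma,\cC)\,[\ol\cC].
\]
For $v\mid p$ and $\sigma=\St$ or $\Lambda$, define $Z^{\rm ord}(\sigma)$ in the same way from the direct summand of $H_*(\sigma)$ on which $\mathsf T_\sigma$ is invertible.

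\begin{lemma}\label{lem:add}
If $\sum n_j[\sigma_j/\varpi]=0$ in the Grothendieck group of representations of $U_v$, then $\sum n_jZ(\sigma_j)=0$. If $v\mid p$, then also $Z^{\rm ord}(\St)=Z^{\rm ord}(\Lambda)$.
\end{lemma}

\begin{proof}
We first show that $H_*(V)$ has support of dimension at most $D-1$ for each subquotient $V$ of a reduced datum at $v$. For $v\in S_1$ this follows at once from Proposition \ref{prop:patch}(2). Let $v\mid p$, and let $I_1$ be the pro-$p$ Iwahori subgroup. Then $V$ is a direct summand of $\Ind_{I_1}^{\cK}V$, which is a successive extension of copies of $\Ind_{I_1}^\cK\F$. The latter is the reduction of $\Ind_{I_1}^\cK\cO$, a direct sum of data. So the bound again follows from Proposition \ref{prop:patch}(2).

Alternating sums of lengths at points of dimension $D-1$ therefore attach to $V$ a cycle on $\Spec R_\infty/\varpi$, and this cycle is additive in $V$. Now let $V=\sigma/\varpi$, and apply \cite[Lemma A.2.7]{Ful} to multiplication by $\varpi$ on each $H_i(\sigma)$. We find that the cycle of $V$ is the sum of the special fibres of the components of $X_\infty(\sigma)$, each counted with its multiplicity.

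For $w\ne v$, the cycles $[\ol\cC_w]$ are linearly independent, by Lemma \ref{lem:ord}(4) and \S\ref{ss:local}. So we may extract the terms belonging to our fixed $\cC_w$. This gives the first claim. The same argument gives the second, since $\St$ and $\Lambda$ have the same reduction and the same Hecke operator modulo $\varpi$, up to a unit.
\end{proof}

\emph{Step 1: places in $S_1$.} This is Taylor's argument \cite{Tay08}. Lemma \ref{lem:add} gives $Z(\one)=Z(\chi)$, which is a multiple $m$ of the special fibre of the unique component of $X(\chi)$. Comparing coefficients shows that each $m(\one,\cC)$ vanishes exactly when $m$ does.

From now on, $v\mid p$.

\smallskip
\emph{Step 2: crystalline components.} By Proposition \ref{prop:domain}, for regular $\sigma$ we have $Z(\sigma)=m_\sigma[\ol X(\sigma)]$ for a single integer $m_\sigma$. Let $\cC$ be a component of $X(\one)$. Apply Lemma \ref{lem:add} to \eqref{eq:brauer}, and take the coefficient of a generic point of $\ol\cC$. By Theorem \ref{thm:CEGS}(1), the term $\sgn$ does not contribute, and
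\[
m(\one,\cC)=\sum_{\dim\sigma=q-1}m_\sigma\,[\ol\sigma:\ol\one]-\sum_{\dim\sigma=q+1}m_\sigma\,[\ol\sigma:\ol\one].
\]
The right side does not depend on $\cC$. Call it $m$.

\smallskip
\emph{Step 3: from $\one$ to $\St$.} Since $q+1$ is a unit, $\Ind_I^\cK\cO=\one\oplus\St$. The Atkin--Lehner involution acts on $H_*(\one)\oplus H_*(\St)$ as a block matrix $(w_{ij})$, and
\[
w_{12}w_{21}=1-w_{11}^2,\qquad w_{21}w_{12}=1-w_{22}^2 .
\]
On an unramified principal series with spherical Hecke eigenvalue $\theta$, the operators $w_{11}$ and $w_{22}$ act by $\theta/(q+1)$ and $-\theta/(q+1)$. By Proposition \ref{prop:patch}(2), these are also their only eigenvalues at the generic point of a component $\cC$ of $X(\one)$, where $\theta$ is now the trace of crystalline Frobenius.

The function $\theta$ is not identically $\pm(q+1)$ on $\cC$. Indeed it is a nonunit on the non-ordinary components, and it is nonconstant on $X_{\rm ord}$. So $w_{12}$ and $w_{21}$ are isomorphisms at the generic point of $\cC$, and $m(\St,\cC)=m(\one,\cC)=m$.

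\smallskip
\emph{Step 4: the remaining component.} Put $m'=m(\St,X_{\rm st})$. On the summand where $\mathsf T_\sigma$ is invertible, its eigenvalue is a unit at every point of the support of characteristic $0$. On the complementary summand it is a nonunit at every such point. Hence
\[
Z^{\rm ord}(\St)=m[\ol X_{\rm ord}]+m'[\ol X_{\rm st}],\qquad Z^{\rm ord}(\Lambda)=m''[\ol Y_\psi]
\]
for some integer $m''$. Here we have used that $Y_\psi$ is irreducible. These two cycles are equal by Lemma \ref{lem:add}. By Lemma \ref{lem:ord}, the support of $[\ol Y_\psi]$ is $\ol X_{\rm ord}\cup\ol X_{\rm st}$, and each of these two sets has a generic point outside the other. Therefore $m=0$, $m''=0$ and $m'=0$ are equivalent. This proves our claim about multiplicities.

\smallskip
\emph{Step 5: conclusion.} The homology of $C(\sigma^0)[1/p]$ is cuspidal, so it lies in degrees $l_0,\dots,2l_0$. It is nonzero, because for $v\mid p$ the generic representation $\pi_v$ has Iwahori-fixed vectors and so contains $\St$. The support of $H_*(\sigma^0)$ has codimension at least $l_0$ over $S_\infty$.

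By \cite[Lemma 6.2]{CG}, the localization $C_\infty(\sigma^0)_{\mathfrak a}$ has homology only in degree $l_0$, and this homology has codimension exactly $l_0$. So some component of $X_\infty(\sigma^0)$ has nonzero multiplicity, and hence all of them do. In particular, $x_\rho\in X_\infty(\sigma^0)$ lies in the support of $H_*(\sigma^0)$. By Proposition \ref{prop:patch}(3) and Nakayama's lemma, the Hecke eigenvalues of $\rho$ occur in the homology of $C(\sigma^0)[1/p]$. Thus $\rho$ is automorphic, and solvable descent completes the proof. \qed

\section{Elliptic curves over CM fields}\label{sec:ell}

\subsection{Cyclic covers branched at two points}
The strategy of reaching an arbitrary elliptic curve through congruences at two primes is due to \cite{OAI,LH}. We claim no novelty for the construction in this subsection.

Let $E:Y^2=G(X)$ be an elliptic curve over $K$. Let $p\ge7$ be prime, put $N=3p$, and assume $\zeta_N\in K$. For $x\in K$, the quadratic twist $E_x:G(x)Y^2=G(X)$ has the rational point $Q=(x,1)$. Put $P=NQ$, and discard the finitely many $x$ with $G(x)=0$ or $2P=0$. Let $h$ be the function on $E_x$ with
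\[
\operatorname{div}h=(P)-(-P)-N(Q)+N(-Q),\qquad h(0)=1 .
\]
The cover $y^N=h$ is branched only at $\pm P$. It has an involution $\iota$ that lifts $-1$ and sends $y$ to $1/y$.

For a nontrivial character $\chi$ of $\mu_N$, let $V_\chi$ be the $\chi$-part of $H^1$ of this cover. It has rank $2$. It has weight zero, because $\iota$ and complex conjugation both exchange $\chi$ and $\chi^{-1}$. Let $\chi_3$ and $\chi_p$ have orders $3$ and $p$. The quotient of $y^3=h$ by $\iota$ has genus one, and its Jacobian $E'$ satisfies $H^1(E')\cong V_{\chi_3}$.

The trace of $\Frob_\wp$ on $V_\chi$ is minus a sum of values of $\chi$, taken over the $\kappa_\wp$-points of $E_x$ other than $\pm P$. For $\chi=\chi_p$ it is congruent modulo a prime above $p$ to $2-\#E_x(\kappa_\wp)$. This is congruent to the trace on $H^1(E_x)$, since $\#\kappa_\wp\equiv1\bmod p$. Writing $\equiv_\ell$ for isomorphism of semisimplified reductions at a prime above $\ell$, we obtain
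\begin{equation}\label{eq:chain}
H^1(E_x)\ \equiv_p\ V_{\chi_p}\ \equiv_3\ V_{\chi_3\chi_p}\ \equiv_p\ H^1(E').
\end{equation}

\begin{lemma}\label{lem:mono}
Let $\chi$ have order $r\in\{3,p\}$, and let $\ell\ne r$ be an odd prime. As $x$ varies, the geometric monodromy of $V_\chi$ modulo a prime above $\ell$ is irreducible. The local monodromy at a point where $Q$ has exact order $N$ is a nontrivial unipotent element.
\end{lemma}

\begin{proof}
After pulling back along $E\to\mathbb P^1$, we may work with the untwisted curve $E$ and a variable point $Q\in E(\mathbb C)$.

Let $Q$ approach a point of order $N$. Then $P$ and $-P$ collide at $0$, and one blow-up separates them. The curve $y^r=h$ acquires a regular semistable model. Its special fibre consists of a connected \'etale cover of $E$ and a rational curve, meeting in $r$ points. The first homology of the dual graph contains each nontrivial character of $\mu_r$ once, and the monodromy pairing on it has discriminant $r$. As $\ell\ne r$, the Picard--Lefschetz formula proves the second assertion.

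Now let $Q$ approach $0$. The limit consists of $r$ copies of $E$ attached to a rational curve. So the local system $V_\chi$ extends over $Q=0$, with fibre $H^1(E)$. If $E$ also varies, over the space of all Weierstrass equations, then the monodromy along the section $Q=0$ is $\SL_2(\Z)$, up to scalars. This group is irreducible modulo $\ell$, and it normalizes the monodromy group $\Gamma$ of the family with $E$ fixed.

A line stable under $\Gamma$ must be the fixed line of the unipotent element found above. It would thus be unique, and so stable under the normalizer of $\Gamma$. This is impossible.
\end{proof}

\subsection{A proof of Theorem \ref{thm:ell}}
Let $E$ be an elliptic curve over a CM field $K$. We may assume that $E$ has no complex multiplication. By Serre's open image theorem, there is a prime $p\ge7$ such that the image of $G_{\widetilde K}$ on $E[p]$ contains $\SL_2(\F_p)$. By solvable descent, we may assume $\zeta_{15p}\in K$. Then $E_x[p]$ is good for every $x$, by Lemma \ref{lem:big}(2).

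By Lemma \ref{lem:mono}, the geometric monodromy groups of $E'[5]$ and $E'[p]$ are $\SL_2(\F_5)$ and $\SL_2(\F_p)$. Also $j(E')$, as a function of $x$, has a pole $x_0$ of order prime to $5$. We choose $x\in K$ with three properties.
\begin{enumerate}
\item For $E'[5]$, $E'[p]$ and $V_{\chi_p}$ modulo $3$, the image of $G_{\widetilde K}$ contains the geometric monodromy group.
\item For some prime $l$ split completely in $K$, Frobenius has distinct eigenvalues on $V_{\chi_p}$ modulo $3$ at every place above $l$.
\item For some prime $u>5$, the valuation of $j(E')$ is negative and prime to $5$ at every place above $u$.
\end{enumerate}
Property (1) holds on a Hilbert subset of $K$. For (2), note that an irreducible group contains an element with distinct eigenvalues. Take $l$ large and split completely in the constant field of the associated cover of the $x$-line. By the Chebotarev theorem for curves over finite fields, (2) then holds on a nonempty set of residue classes above $l$. For (3), take $u\ne l$ large and split completely in $K(x_0)$, and ask that $x-x_0$ have valuation one at each place above $u$. Hilbert subsets satisfy weak approximation \cite{Eke}, so such an $x$ exists.

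By (1), (2) and Lemma \ref{lem:big}(2), the representations $E'[5]$, $E'[p]$ and $V_{\chi_p}$ modulo $3$ are good.

We next show that $E'$ is modular. For this we may replace it by a quadratic twist with multiplicative reduction at all places above $u$. By (3), $E'[5]$ is then ramified at each of them. Apply Theorem \ref{thm:AKT} and Remark \ref{rk:u} to $E'[5]$, with $F^{\rm av}=K(E'[5])$. We obtain a solvable CM extension $F'/K$, split above $u$, and a modular curve $E''/F'$ with $E''[5]\cong E'[5]$. This representation is still good over $F'$.

At each place above $u$, inertia acts on $E''[5]$ through a unipotent group of order $5$. So $E''$ has multiplicative reduction there. The exceptional case of Theorem \ref{thm:lift} now shows that $E'$ is modular over $F'$, and hence over $K$.

Finally, apply Theorem \ref{thm:lift} three times along \eqref{eq:chain}, from right to left. It follows that $E_x$ is modular, and therefore so is $E$. \qed

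\section{Galois representations of Gauss hypergeometric data}\label{sec:hg}

The exponents of \eqref{eq:curve} at $0,1,1/t,\infty$ are $b,-b,-a,a$. Their fractional parts add up to $2$, and the same is true after multiplication by any unit modulo $M$. So $W(a,b;t)$ has weight zero. By \eqref{eq:trace}, over a field where both sides are defined,
\begin{equation}\label{eq:cong}
W(a,b;t)\equiv_\ell W(a',b';t)\qquad\text{if }a-a',\ b-b'\in\Z[1/\ell].
\end{equation}

\subsection{An auxiliary prime}
Fix $M$, a CM field $K$ containing $\zeta_M$, and $t\in K\smallsetminus\{0,1\}$. The next result is modelled on \cite[Theorem 4.3]{MPV}. In our setting we must also obtain decomposed genericity.

\begin{prop}\label{prop:aux}
There are an integer $s$ and a set of primes $p\nmid30sM$ of positive density with the following property. For each such $p$, all large $k$, all $a,b\in\frac1M\Z$ and all odd primes $\ell\mid M$, the reduction of
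\[
W_k(a,b):=W\Big(a+\frac s{p^k},\,b+\frac1{p^k};\,t\Big)
\]
at any prime above $\ell$ is good over $K(\zeta_{p^k})$, and is not exceptional.
\end{prop}

\begin{proof}
\emph{Choice of $s$ and $p$.} Put $H(x)=\frac x{1-x}(1-tx)^{-s}$. The zeros $x_1,x_2$ of $H'/H$ are the roots of
\[
1+(s-1)tx-stx^2,\qquad\text{with discriminant }\ \mathcal D=(s-1)^2t^2+4st .
\]
As a polynomial in $s$, $\mathcal D$ has discriminant $16t^2(1-t)\ne0$. Fix a prime $l'$ above which $t$ and $1-t$ are units. By Hilbert irreducibility, we can choose a positive multiple $s$ of $l'$ for which $\mathcal D$ is not a square in $\widetilde K$.

Let $\nu>0$ be the valuation of $s$ at a place above $l'$. One root $x_1$ is a unit, and $1-tx_1=-stx_1(1-x_1)$ has valuation $\nu$. The other root has valuation $-\nu$. So $c=H(x_1)/H(x_2)$ has valuation $-2s\nu$. In particular, $c$ is not a root of unity.

Let $p\nmid30sM$ be split completely in $\widetilde K$, with a place $v$ that is inert in $\widetilde K(\sqrt{\mathcal D})$ and at which $t$, $1-t$ and $\mathcal D$ are units. Such primes have positive density. Modulo $v$, the points $x_1,x_2,0,1,1/t,\infty$ are distinct. So $c$ is a unit in $\Q_{p^2}$, the unramified quadratic extension of $\Q_p$. Write $c=\zeta c_0^{p^{k_0}}$, where $\zeta$ is a root of unity of order prime to $p$ and $c_0$ is not a $p$-th power in $\Q_{p^2}$.

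\smallskip
\emph{The local representation.} The completion of $\widetilde K(\zeta_{p^k})$ above $v$ is $L=\Q_p(\zeta_{p^k})$. The representation $W_k(a,b)$ is an eigenspace in $H^1$ of the $(\mu_{p^k}\times\mu_M)$-cover
\[
y^{p^k}=H(x),\qquad z^M=x^{Mb}(1-x)^{-Mb}(1-tx)^{-Ma},
\]
for a character that is faithful on $\mu_{p^k}$.

Put $\Pi=\zeta_p-1$ and choose $\varrho$ with $\varrho^2=p^{k-1}\Pi^p$. On the disc $x=x_j+\varrho w$, $|w|\le1$, the equation for $z$ splits over an unramified extension. Since $x_j$ is a simple zero of $H'/H$ modulo $v$, on this disc we have
\[
H(x)=H(x_j)\,H_1(w)^{p^{k-1}},\qquad H_1=1+\Pi^p(\kappa_jw^2+\text{smaller terms}),
\]
with $\kappa_j$ a unit. Choose $\theta_j$ with $\theta_j^{p^k}=H(x_j)$, and substitute $y=\theta_j(1+\Pi y')$. The preimage of the disc is then a disjoint union of $Mp^{k-1}$ affinoids, permuted transitively by the covering group. Each has stabilizer $\mu_p$ and has good reduction isomorphic to
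\[
y'^{\,p}-y'=\kappa_jw^2 .
\]
These curves are components of the stable reduction. The $H^1$ of each contains every nontrivial character of $\mu_p$ once. So each of the two discs contributes one line to $W_k(a,b)$, and together they account for the whole space.

The group $G_L$ permutes the two lines as it permutes $x_1$ and $x_2$, hence nontrivially. The inertia group of $L(\varrho)$ acts on the $j$-th line through the Kummer character of $\theta_j$. The ratio of the two inertial characters is thus a Kummer character of $c^{1/p^k}$.

The polynomial $Y^p-c_0$ has nonabelian Galois group over $\Q_{p^2}$. So $c_0$ is not a $p$-th power in the abelian extension $L^{\rm ur}$, nor in $L^{\rm ur}(\varrho)$. The ratio therefore has order $p^{k-k_0}$ for $k\ge k_0$.

Let $k>k_0$. Since $\ell\ne p$, the reduction $\ol W$ of $W_k(a,b)$ is irreducible on $G_L$, and its projective image contains an element of order $p^{k-k_0}\ge7$. In particular, $\ol W$ is not exceptional.

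\smallskip
\emph{Decomposed genericity.} Put $\mathcal G=G_{\widetilde K(\zeta_{p^k})}$, a normal subgroup of $G_\Q$. Let $\mathcal Z\subset\mathcal G$ be the set of elements that have a repeated eigenvalue on $\ol W$. By Dickson's classification, the projective image of $\mathcal G$ is dihedral of order at least $2p^{k-k_0}$, or is $\PSL_2(\F_Q)$ or $\PGL_2(\F_Q)$ with $Q\ge p^{k-k_0}-1$. In each case $\mathcal Z$ has Haar measure at most $3/(p^{k-k_0}-1)$.

Suppose that $\gamma\in G_{\widetilde K}$ acts on $\mu_{p^k}$ by a power of $\ell^{\phi(M)}$, where $\phi$ is Euler's function. By \eqref{eq:trace}, conjugating $\ol W$ by $\gamma$ has the same effect as applying a power of Frobenius to its coefficients. So $\gamma$ normalizes $\mathcal Z$. Such $\gamma$ form a subgroup of $G_\Q$ whose index is bounded independently of $k$.

Hence $\mathcal Z$ has boundedly many conjugates under $G_\Q$, and for large $k$ they do not cover $\mathcal G$. By Chebotarev, there is a prime $l$, split completely in $\widetilde K(\zeta_{p^k})$, such that Frobenius has distinct eigenvalues on $\ol W$ at every place above $l$. As $\zeta_\ell\in K$, we have $l\equiv1\bmod\ell$. So $\ol W$ is good. There are only finitely many $\ell$ and finitely many $(a,b)$ modulo $\Z$, so one bound on $k$ serves for all of them.
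\end{proof}

\subsection{A proof of Theorem \ref{thm:hg}}\label{ss:proofhg}
Consider the following three pencils.
\[
\begin{array}{|c|c|c|}
\hline
(a_0,b_0)&\text{elliptic curve}&\text{fibres at }0,1,\infty\\ \hline
(\frac12,\frac12)&y^2=x(x-1)(x-t)&I_2,\ I_2,\ I_2^*\\ \hline
\pm(\frac13,\frac23)&y^2+3xy+ty=x^3&I_3,\ I_1,\ IV^*\\ \hline
\pm(\frac14,\frac34)&y^2=x^3+2x^2+tx&I_2,\ I_1,\ III^*\\ \hline
\end{array}
\]
In each row, rigidity of hypergeometric local systems shows that $W(a_0,b_0;t)$ is a twist of $H^1$ of the curve. Both have weight zero, so the twist has finite order.

Let $\mathcal E$ be the set of $t$ that lie in some CM field and for which one of these pencils has complex multiplication at $t$ or at $t/(t-1)$. If a singular modulus lies in a CM field, then complex conjugation is central in the Galois group of the corresponding ring class field over $\Q$. The class group of the order is then killed by $2$. By Chowla \cite{Cho} there are only finitely many such orders, so $\mathcal E$ is finite.

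Now let $a,b,K,t$ be as in the theorem. Replacing $x$ by $1-x$ in \eqref{eq:trace} shows that $W(a,b;t)$ is a finite order twist of $W(a,-b;t/(t-1))$. So we may assume that $a+b$ has odd denominator and that the denominator of $a-b$ is not divisible by $4$. The $2$-primary part of $(a,b)$ in $(\Q/\Z)^2$ is then $(\alpha,-\alpha)$ with $4\alpha=0$. It agrees with the $2$-primary part of some $(a_0,b_0)$ in the table.

The corresponding elliptic curve has no complex multiplication, because $t\notin\mathcal E$. By Theorem \ref{thm:ell}, $W(a_0,b_0;t)$ is automorphic over every CM field over which it is defined.

If $W(a,b;t)$ is a sum of two Hecke characters, or is induced from one, then it is automorphic. Otherwise it stays irreducible on open subgroups. By solvable descent, we may then replace $M$ by $12M$ and $K$ by $K(\zeta_{12M})$. By Lemma \ref{lem:big}, we can choose $p$ in Proposition \ref{prop:aux} so that the reductions above $p$ of both $W(a,b;t)$ and $W(a_0,b_0;t)$ are good over every $K(\zeta_{p^k})$. Fix a large $k$.

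Let $\ell_1,\dots,\ell_n$ be the odd primes dividing $M$. Pass from $(a_0,b_0)$ to $(a_n,b_n)=(a,b)$ modulo $\Z$ by changing the $\ell_i$-primary part at the $i$-th step. Over $K(\zeta_{p^k})$, \eqref{eq:cong} gives
\[
W(a_0,b_0;t)\ \equiv_p\ W_k(a_0,b_0)\ \equiv_{\ell_1}\ W_k(a_1,b_1)\ \equiv_{\ell_2}\ \cdots\ \equiv_{\ell_n}\ W_k(a,b)\ \equiv_p\ W(a,b;t).
\]
Every residual representation in this chain is good and not exceptional. For the two outer congruences this follows from the choice of $p$, and for the others from Proposition \ref{prop:aux}. Theorem \ref{thm:lift} carries automorphy from left to right, and solvable descent from $K(\zeta_{p^k})$ to $K$ finishes the proof. \qed

\end{document}
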